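\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Trace}{Trace}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\newcommand{\Irr}{\mathrm{Irr}^*}
\newcommand{\Edir}{E^{\mathrm{dir}}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}

\title[The Alon Bound for Galois Covers]
{On the Alon Bound for Galois Covers: Nearly Optimal Towers of Graphs and
Hyperbolic Surfaces}
\author{Claude}
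\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C48, 58J50; Secondary 11F72, 60B20}

\begin{abstract}
We show that the optimal spectral gap of graphs and of hyperbolic surfaces can
be approached arbitrarily closely by \emph{Galois} covers of a fixed base.

Our first main theorem says that if a base graph has degrees at most $d$, and
girth larger than a constant depending only on $d$ and $\epsilon$, then a random
Galois cover with group $\PSL_2(\FF_p)$ satisfies the Alon bound to within
$\epsilon$, with probability $1-O(p^{-1/2})$. It follows that in every degree
there are infinite families of nearly Ramanujan graphs whose automorphism groups
have boundedly many orbits.

Our second main theorem is the analog for surfaces. It yields, for each
$\epsilon>0$, a finite index subgroup of the modular group with a chain of normal
subgroups, of trivial intersection, that satisfy Selberg's conjecture with
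$1/4-\epsilon$ in place of $1/4$. These are not claimed to be congruence
subgroups. The best previous constant that we know for a Galois tower is the
Kim--Sarnak bound $975/4096$.

The proofs restrict expectations to tangle-free covers, as do those of Friedman and
Kohler, and remove outlying eigenvalues by resampling one edge of the base at a time.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The goal of this article is to determine how large the spectral gap can be along
a \emph{Galois tower}. By this we mean a sequence of connected finite covers
$Z\leftarrow Z_1\leftarrow Z_2\leftarrow\cdots$, of degrees tending to infinity,
with each $Z_n\to Z$ Galois. Equivalently, we ask for the best constant in
Lubotzky's property $(\tau)$ for chains of normal subgroups. There are two
classical barriers: the second eigenvalue of large $d$-regular graphs cannot
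stay below $2\sqrt{d-1}$ by a fixed amount \cite{Nil}, and the first
Laplace eigenvalue of large closed hyperbolic surfaces cannot stay above
$1/4$ by a fixed amount \cite{Hub}. We prove that Galois towers come within any
$\epsilon>0$ of both barriers, for graphs in every degree $d\ge3$.

The base of our towers depends on $\epsilon$. In particular we do not prove the
stronger conjecture that random Cayley graphs are nearly Ramanujan, which is the
case of a base with one vertex.

\subsection{Historical Context}

Selberg \cite{Sel} conjectured that the principal congruence covers of the
modular surface have no nonzero eigenvalue below $1/4$. He proved this with
$3/16$, and Kim and Sarnak \cite{KS} reached $975/4096=0.238\ldots$\,. For graphs,
the corresponding arithmetic statements are theorems \cite{LPS,Mar,Mor}, and
give Ramanujan Galois towers when $d-1$ is a prime power.

If one gives up the Galois property, much more is known. Friedman \cite{Fri}
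proved Alon's conjecture that random regular graphs are nearly Ramanujan.
Friedman and Kohler \cite{FK} treated random covers of a regular base, and
Bordenave and Collins \cite{BC} an arbitrary base. Exactly Ramanujan graphs exist
in all degrees \cite{MSS,HMY}. Hide and Magee \cite{HM} found surfaces with
$\lambda_1\to1/4$; for covers of closed surfaces see \cite{LM,MPvH}, and for a
survey see \cite{Pet}. These random covers have monodromy in $S_n$, and their
spectrum involves only the standard representation. Cassidy \cite{Cas} controls
the representations of $S_n$ that occur in its action on $k$-tuples, for
$k\le n^{\alpha}$ and $\alpha<1/20$. A Galois cover involves \emph{all}
irreducible representations of its group.

For random Galois covers of a fixed base, the results that we know give a gap
that is positive but not optimal. The basic one is that of Bourgain and Gamburd
\cite{BG} for $\SL_2(\FF_p)$; see \cite{BGGT,Sab} for other groups. The optimal
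bound is conjectured on numerical grounds \cite{LR,RS}, and the analogous
question for $S_n$ is posed in \cite{Mag}. Nearly optimal bounds are known for
abelian covers when the base grows with the group \cite{JMOPT}. As far as we
know, it was open whether nearly optimal Galois towers exist for surfaces, and for
graphs when $d-1$ is not a prime power.

Our proof shares one device with the strategy of \cite{FK}, which goes back to \cite{Fri}.
Expected traces are spoiled by rare local configurations, called
\emph{tangles}. One therefore (1) takes expectations only over covers that are
free of tangles, and (2) shows by a \emph{sidestepping} argument that the
expected number of outlying eigenvalues of such covers is smaller than a high
power of the degree of the cover would suggest. In \cite{FK} the second step
uses expansions of expected traces in powers of $1/n$. For $\PSL_2(\FF_p)$ the
expected traces count points on varieties, and we have no such expansions.

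We restrict expectations as in (1), and remove outliers by resampling. Traces of
tangle-free covers show only that outliers form a fraction $p^{-c}$ of the
spectrum; this is a density estimate of the kind used by Sarnak and Xue
\cite{SX}. We then show that resampling single edges gains a further factor
$p^{-c}$, at the price of an arbitrarily small change of threshold, and we
repeat this a bounded number of times. Deleting or resampling one edge is the
familiar cavity method of random matrix theory. We also borrow Haagerup's
decomposition of operators on a tree \cite{Haa}.

\subsection{Organization of This Article}

Section~\ref{se_basic} fixes terminology, and Section~\ref{se_results} states the
results of most interest for applications. They follow from one theorem about
operators on covers, which we state in Section~\ref{se_main} after the definitions of
Section~\ref{se_walks}. Its proof occupies
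Sections~\ref{se_traces}--\ref{se_proof}. We deduce the results on graphs in
Section~\ref{se_towers} and those on surfaces in Section~\ref{se_surfaces}. An
appendix lists our terminology.

\section{Basic Terminology}\label{se_basic}

\subsection{Conventions Regarding Graphs}

A graph $B$ has vertices $V_B$, edges $E_B$, and directed edges $\Edir_B$, with
tail and head maps $t,h$ and a reversal $\iota$ without fixed points. Base graphs
are finite and connected. Throughout, $d\ge3$ is an upper bound on their degrees.
We write $\widehat B$ for the universal cover of $B$, which is a tree.

Representations are unitary. For a finite group $G$, we let $\Irr(G)$ be the set
of its nontrivial irreducible representations, up to isomorphism. For a prime
$p\ge5$ we put $G_p=\PSL_2(\FF_p)$. The symbols $\|\cdot\|$ and
$\|\cdot\|_{\HS}$ denote the operator and Hilbert--Schmidt norms.

\subsection{Galois Covers and Our Model}

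\begin{definition}\label{de_connection}
A \emph{$G$-connection} on $B$ is a map $\sigma\colon\Edir_B\to G$ with
$\sigma(\iota e)=\sigma(e)^{-1}$. Its \emph{cover} $B_\sigma$ has vertex set
$V_B\times G$ and, for each $e\in\Edir_B$ and $x\in G$, a directed edge from
$(te,x)$ to $(he,\sigma(e)x)$.
\end{definition}

The group $G$ acts freely on $B_\sigma$ by right multiplication, with quotient
$B$. Hence $B_\sigma\to B$ is Galois with group $G$ whenever $B_\sigma$ is
connected.

\begin{definition}\label{de_model}
The model $\cC_p(B)$ is the uniform distribution on $G_p$-connections on $B$.
Thus the values of $\sigma$ on different edges are independent and uniform.
\end{definition}

\subsection{New Eigenvalues}

\begin{definition}\label{de_nonalon}
The \emph{new} adjacency eigenvalues of $B_\sigma$ are those on the functions
that sum to zero on each fibre. We let
$\mathrm{NonAlon}_B(B_\sigma;\epsilon)$ be the number of them, with
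multiplicity, whose absolute value exceeds $\|A_{\widehat B}\|+\epsilon$, where
$A_{\widehat B}$ is the adjacency operator of $\widehat B$.
\end{definition}

When $B$ is $d$-regular, $\|A_{\widehat B}\|=2\sqrt{d-1}$.

\section{Some Results of This Article}\label{se_results}

\begin{theorem}\label{th_first}
For every $d\ge3$ and $\epsilon>0$ there is a $g$ with the following property. If
$B$ has degrees at most $d$ and girth at least $g$, then there is a $C$ such that
for all primes $p\ge5$,
$$
\Prob_{\sigma\in\cC_p(B)}\bigl[\mathrm{NonAlon}_B(B_\sigma;\epsilon)>0\bigr]
\le Cp^{-1/2}.
$$
\end{theorem}

Note that $B$ need be neither regular nor an expander, and that it stays fixed as
$p\to\infty$.

\begin{corollary}\label{co_graphs}
For every $d\ge3$ and $\epsilon>0$ there are a $d$-regular graph $B$ and a Galois
tower $B\leftarrow B_1\leftarrow B_2\leftarrow\cdots$, with girth tending to
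infinity, such that every adjacency eigenvalue of $B_n$, apart from the simple
eigenvalue $d$, has absolute value at most $2\sqrt{d-1}+\epsilon$.
\end{corollary}

In particular the automorphism group of each $B_n$ has at most $\#V_B$ orbits on
vertices. We also remark that a cover in Theorem~\ref{th_first} with $N$ vertices
is specified by $O(\log N)$ random bits, and that a neighbour of a vertex is found
by one multiplication of $2\times2$ matrices. The comparable randomized
construction of \cite{MOP} uses $O(\log^2N)$ bits.

\begin{theorem}\label{th_second}
Let $X$ be a connected, orientable, complete hyperbolic surface of finite area,
and let $0<\epsilon<1/4$. There are a connected finite cover $X'\to X$, primes
$p_1<p_2<\cdots$, and a Galois tower
$X'\leftarrow X_1\leftarrow X_2\leftarrow\cdots$ such that
\begin{enumerate}
\item the Galois group of $X_n\to X'$ is $G_{p_1}\times\cdots\times G_{p_n}$;
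\item the Laplacians of $X_n$ and of $X$ have the same spectrum in
$[0,1/4-\epsilon)$, including multiplicities; and
\item if $X$ has cusps, then the groups $\pi_1(X_n)$ have trivial intersection.
\end{enumerate}
\end{theorem}

Below, $\lambda_1$ denotes the infimum of the nonzero Laplace spectrum.

\begin{corollary}\label{co_selberg}
Let $\epsilon>0$.
\begin{enumerate}
\item There are a finite index subgroup $\Lambda\subset\PSL_2(\mathbb Z)$ and
finite index normal subgroups $\Lambda_1\supset\Lambda_2\supset\cdots$ of
$\Lambda$, with trivial intersection, such that
$\lambda_1(\Lambda_n\backslash\HH)\ge1/4-\epsilon$ for all $n$.
\item There is a closed arithmetic hyperbolic surface with a Galois tower
$\{X_n\}$ such that $\lambda_1(X_n)\ge1/4-\epsilon$ for all $n$.
\end{enumerate}
\end{corollary}

By the second part and \cite{Hub}, the supremum of $\lim_n\lambda_1(X_n)$ over
all Galois towers of closed hyperbolic surfaces is exactly $1/4$. We do not know
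whether it is attained.

\section{Definitions Regarding Walks, Kernels, and Tangles}\label{se_walks}

Our induction passes through operators of larger and larger range, even when
one is interested only in adjacency matrices. We now set up these operators.

\subsection{Walks and Kernels}

A walk $w=(e_1,\ldots,e_\ell)$ is \emph{non-backtracking}, or \emph{NB}, if
$e_{i+1}\ne\iota e_i$ for all $i<\ell$. We allow a walk of length zero at each
vertex. We write $tw$ and $hw$ for the first and last vertices of $w$, and
$$
\sigma(w)=\sigma(e_\ell)\cdots\sigma(e_1)
$$
for its \emph{holonomy}. The girth of $B$ is the least positive length of a
closed NB walk. At most $d^{r+1}$ NB walks of length at most $r$ start at a given
vertex. For $x,y\in V_{\widehat B}$ we let $[x,y]$ be the image in $B$ of the
geodesic from $x$ to $y$.

\begin{definition}\label{de_kernel}
A \emph{kernel} on $B$ of \emph{size} $k$ and \emph{radius} $r$ is a function $a$
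from NB walks to $k\times k$ complex matrices that vanishes on walks of length
greater than $r$. Its \emph{lift} is the operator $\widehat a$ on
$\ell^2(V_{\widehat B})\otimes\CC^k$ whose $(y,x)$ block is $a([x,y])$. We put
$\|a\|=\|\widehat a\|$.
\end{definition}

The lifts are exactly the operators of finite range that commute with the deck
group of $\widehat B$. We use this to define products and adjoints of kernels.
Radii add under multiplication, and $\|a(w)\|\le\|a\|$ for every $w$.

\begin{definition}\label{de_twisted}
For a $G$-connection $\sigma$ and a representation $\pi$ of $G$ on $V_\pi$, the
\emph{twist} of $a$ is the operator
$$
a_{\pi,\sigma}=\sum_{w}E_{hw,tw}\otimes a(w)\otimes\pi(\sigma(w))
\quad\text{on}\quad \ell^2(V_B)\otimes\CC^k\otimes V_\pi ,
$$
where $E_{v,u}$ is a matrix unit. If $a$ is self-adjoint, then $N_\pi(s,\sigma)$
denotes the number of eigenvalues of $a_{\pi,\sigma}$ of absolute value greater
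than $s$.
\end{definition}

Removing a backtrack from a walk does not change its holonomy. Hence
$a\mapsto a_{\pi,\sigma}$ respects products and adjoints. By the Schur test, a
kernel of radius $r$ satisfies
\begin{equation}\label{eq_trivial}
\|a_{\pi,\sigma}\|\le d^{r+1}\|a\|.
\end{equation}

For example, let $a$ equal $1$ on walks of length one and $0$ otherwise. Then
$\widehat a=A_{\widehat B}$. Decomposing the regular representation of $G$ shows that the
new eigenvalues of $B_\sigma$ are those of the $a_{\pi,\sigma}$ with
$\pi\in\Irr(G)$.

\subsection{Tangles}

\begin{definition}\label{de_tangle}
Let $n_p=\lfloor\log p/(4\log d)\rfloor$. A \emph{tangle} of a $G_p$-connection
$\sigma$ is a closed NB walk $w$, of length between $1$ and $n_p$, with
$\sigma(w)=1$. If there is none, then $\sigma$ is \emph{tangle-free}.
\end{definition}

Equivalently, $\sigma$ is tangle-free when $B_\sigma$ has girth greater than
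$n_p$. The tangles of \cite{FK} are denser than a single cycle. In a Galois cover
one short cycle is repeated along a whole fibre, so we exclude these as well.

\section{The Main Theorem on Kernels}\label{se_main}

\begin{theorem}\label{th_kernels}
For all $d\ge3$, $r\ge1$, and $\epsilon>0$ there is a $g=g(d,r,\epsilon)$ with
the following property. Let $B$ have degrees at most $d$ and girth at least $g$,
and let $a$ be a self-adjoint kernel on $B$ of radius $r$ and of any size. Then
there is a $C$ such that for all primes $p\ge5$,
$$
\Prob_{\sigma\in\cC_p(B)}\Bigl[\,\max_{\pi\in\Irr(G_p)}\|a_{\pi,\sigma}\|>
(1+\epsilon)\|a\|\,\Bigr]\le Cp^{-1/2}.
$$
\end{theorem}

It matters that $g$ does not depend on the size of $a$, since this is what allows
us to build towers.

Let us outline the proof. Suppose that $\|a\|\le1$, and that $f$ is an
eigenvector of $a_{\pi,\sigma}$ whose eigenvalue has absolute value well above
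$1$. Resample the connection on one edge $e$. The vector $f$ stays close to the
space of outliers of the resampled operator. This space is independent of
$\sigma(e)$, and it has small dimension by Section~\ref{se_traces}.

Next we sort the walks in a high power of $a$ by their middle edge. This shows
that one of two things happens:
\begin{enumerate}
\item the operators $\pi(\sigma(e))$ correlate with these small independent
spaces; or
\item an auxiliary kernel, the \emph{certificate} of Section~\ref{se_cert}, has
an outlier whose exponential rate per unit radius is larger by a fixed factor.
\end{enumerate}
The first alternative is unlikely, by Schur's lemma. The second is excluded by
downward induction on the rate, which starts from \eqref{eq_trivial}.

\section{Traces of Tangle-Free Covers}\label{se_traces}

This is the only section in which we use anything about $G_p$ beyond the bound
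$\#G_p\le p^3$.

\subsection{The Probability of a Tangle}

The following estimate is known; see \cite{GHSSV}.

\begin{lemma}\label{le_tangles}
For each $B$ there is a $C$ such that $\sigma\in\cC_p(B)$ is tangle-free with
probability at least $1-Cp^{-1/2}$.
\end{lemma}

\begin{proof}
Let $m=\#E_B$, and let $w$ be a closed NB walk of length $\ell\ge1$. Its holonomy
is a nontrivial reduced word $u$ of length $\ell$ in $m$ independent uniform
elements, which we lift to uniform elements of $\SL_2(\FF_p)$. Except with
probability $m/(p+1)$, each has the form
$$
\begin{pmatrix} y& yz\\ xy& xyz+y^{-1}\end{pmatrix},
\qquad x,z\in\FF_p,\quad y\in\FF_p^\times,
$$
and conditionally on this all the parameters are independent and uniform.
Multiplying such a matrix or its inverse by $y$ gives polynomial entries of degree
at most $4$. So $u$ is a scalar multiple of a matrix with polynomial entries of
degree at most $4\ell$.

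The two off-diagonal entries and the difference of the diagonal entries cannot
all be the zero polynomial. Otherwise, by Zariski density, $u$ would be a law in
$\PSL_2(\FF_p(T))$, a group that contains a nonabelian free group \cite{Tits}. The
Schwartz--Zippel lemma therefore gives
$\Prob[\sigma(w)=1]\le(m+4\ell)/(p-1)$. We conclude by summing over the at most
$(\#V_B)\,d\,p^{1/4}$ closed NB walks of length at most $n_p$.
\end{proof}

\subsection{Outliers Are Sparse}

\begin{lemma}\label{le_sparse}
Let $a$ be a self-adjoint kernel of radius $r\ge 1$ with $\|a\|\le1$. Let
$\tau>0$ and $c=\tau/(5\log d)$. For all sufficiently large $p$, all tangle-free
$\sigma$, all $\pi\in\Irr(G_p)$, and all $s\ge e^{0.9\tau r}$, we have
$$
N_\pi(s,\sigma)\le p^{-c}\dim\pi .
$$
\end{lemma}

\begin{proof}
We have $\dim\pi\ge(p-1)/2$, and the centralizer of any $x\ne1$ in $G_p$ has order at
most $p+1$. By the orthogonality relations,
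$$
|\Trace\pi(x)|\le\sqrt{p+1}\le3p^{-1/2}\dim\pi\qquad(x\ne1).
$$
Let $k$ be the size of $a$, and let $\ell=\lfloor n_p/(2r)\rfloor$. Then
$$
\Trace\bigl(a_{\pi,\sigma}^{2\ell}\bigr)=
\sum_{w}\Trace\bigl(a^{2\ell}(w)\bigr)\,\Trace\pi(\sigma(w)),
$$
where $w$ runs over the closed NB walks of length at most $n_p$. The first factor
has absolute value at most $k$. There are $\#V_B$ walks of length zero. There are
at most $(\#V_B)\,d\,p^{1/4}$ others, and their holonomies are nontrivial. So for
large $p$ the trace is at most $2k(\#V_B)\dim\pi$.

On the other hand, the trace is at least $s^{2\ell}N_\pi(s,\sigma)$, and
$s^{2\ell}\ge e^{0.9\tau(n_p-2r)}$. The last quantity is at least a positive
constant times $p^{0.225\tau/\log d}$. Since $0.225>1/5$, the lemma follows.
\end{proof}

\section{Middle Edges and Certificates}\label{se_cert}

\begin{definition}\label{de_middle}
The two \emph{middle positions} of a walk $w$ of length $\ell\ge1$ are
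$\lfloor(\ell+1)/2\rfloor$ and $\lceil(\ell+1)/2\rceil$; they coincide if $\ell$
is odd. For $e\in E_B$, let $\mu_e(w)\in\{0,1/2,1\}$ be the proportion of these
two positions at which $w$ traverses $e$, in either direction. On walks of length
zero we put $\mu_e=0$. For a self-adjoint kernel $b$, define
$$
b_e(w)=\mu_e(w)b(w),\qquad b^\sharp=\sum_{e\in E_B}b_e^2 .
$$
We call $b^\sharp$ the \emph{certificate} of $b$.
\end{definition}

Reversing a walk exchanges its middle positions, so each $b_e$ is self-adjoint.
Moreover
\begin{equation}\label{eq_split}
b=b_0+\sum_{e\in E_B}b_e ,
\end{equation}
where $b_0$ is the restriction of $b$ to walks of length zero. Although
$b^\sharp$ is quadratic in $b$, its radius does not double. Our induction rests
on this fact.

\begin{lemma}\label{le_cert}
Let $b$ be a self-adjoint kernel of radius $L\ge1$ with $\|b\|\le1$, and let $B$
have girth at least $L+2$. Then $b^\sharp$ has radius $L$, and
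$\|b^\sharp\|\le16L^4$.
\end{lemma}

\begin{proof}
Suppose that the $(z,x)$ block of the lift of $b_e^2$ is nonzero. Then there is a
$y$ such that the geodesics from $x$ to $y$ and from $y$ to $z$ have length at
most $L$, and each has a lift of $e$ in a middle position. The vertex $y$ is
within distance $L/2$ of both lifts. If they were distinct, then two distinct
lifts of one vertex of $B$ would be at distance at most $L+1$, contrary to the
bound on the girth. So the two lifts coincide. Both $x$ and $z$ then lie on the
side of this edge opposite to $y$, within distance $L/2$ of the endpoint on that
side. Hence $x$ and $z$ are at distance at most $L$, which proves the first claim.

For the second claim, choose a root of $\widehat B$. Say that $(x,y)$ has
\emph{type} $(i,j)$ if the geodesic from $x$ to $y$ makes $i$ steps towards the
root and then $j$ steps away from it. Let $b^{i,j}$ be the part of $\widehat b$ on
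pairs of this type. Let $\Pi_{v,i}$ be the coordinate projection onto the
descendants of $v$ that are exactly $i$ generations below $v$. Then
$$
b^{i,j}=\sum_v\Pi_{v,j}\,\widehat b\,\Pi_{v,i}
-\sum_{v\ne\text{root}}\Pi_{v,j-1}\,\widehat b\,\Pi_{v,i-1},
$$
where the second sum is omitted if $ij=0$. In each sum the projections on either
side are mutually orthogonal. Hence $\|b^{i,j}\|\le2$.

Now choose signs $\xi_e=\pm1$ for $e\in E_B$. Among pairs of type $(i,j)$, the
edge in a given position of the geodesic depends only on $x$ if the position is
at most $i$, and only on $y$ otherwise. So the part of type $(i,j)$ of the lift
of $\sum_e\xi_eb_e$ is an average of two operators, each of which is $b^{i,j}$
multiplied on one side by a diagonal matrix of signs. There are
$L(L+3)/2\le2L^2$ types with $1\le i+j\le L$. It follows that
$\|\sum_e\xi_eb_e\|\le4L^2$. Finally, $b^\sharp$ is the average of
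$(\sum_e\xi_eb_e)^2$ over all choices of signs.
\end{proof}

\section{Sidestepping by Resampling}\label{se_sidestep}

In this section $a$ is a self-adjoint kernel of radius $r\ge1$ with $\|a\|\le1$, and
$R$ is a positive even integer. We put
$$
b=a^R,\qquad L=rR,\qquad m=\#E_B ,
$$
and we assume that $B$ has girth at least $L+2$. We fix a finite group $G$ and an
irreducible representation $\pi$, and write $K_e=(b_e)_{\pi,\sigma}$.

\subsection{A Deterministic Inequality}

\begin{lemma}\label{le_cavity}
Let $s>\eta>0$, and put $C_1=1+4d^{3r+3}/\eta^2$. Let $\sigma$ be a connection
such that
\begin{equation}\label{eq_certified}
s^R\ge2+3C_1\bigl\|b^\sharp_{\pi,\sigma}\bigr\|^{1/2}.
\end{equation}
For each $e\in E_B$, let $\sigma^e$ be any connection that agrees with $\sigma$
off $e$. Let $P_e$ be the spectral projection of $a_{\pi,\sigma^e}$ for the
eigenvalues of absolute value greater than $s-\eta$. Then
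$$
N_\pi(s,\sigma)\le m\sum_{e\in E_B}\|P_eK_eP_e\|_{\HS}^2 .
$$
\end{lemma}

\begin{proof}
Write $A=a_{\pi,\sigma}$, $A_e=a_{\pi,\sigma^e}$, and
$\beta=\|b^\sharp_{\pi,\sigma}\|^{1/2}$. Let $f$ be a unit eigenvector of $A$
with eigenvalue $\lambda$, where $|\lambda|>s$, and put $f_e=(1-P_e)f$.

We first bound the $f_e$. By \eqref{eq_trivial}, $\|A-A_e\|\le2d^{r+1}$. The
vector $(A-A_e)f$ depends only on the values of $f$ at vertices within distance
$r-1$ of an endpoint of $e$, and a given vertex is this close to at most
$d^{r+1}$ edges. Hence
$$
\sum_e\|(A-A_e)f\|^2\le4d^{3r+3}.
$$
We have $(\lambda-A_e)f=(A-A_e)f$. On the range of $1-P_e$, all eigenvalues of
$\lambda-A_e$ have absolute value at least $\eta$. Therefore
\begin{equation}\label{eq_response}
\sum_e\|f_e\|^2\le C_1 .
\end{equation}

Next, $\sum_eK_e^2=b^\sharp_{\pi,\sigma}$, so $\sum_e\|K_ef\|^2\le\beta^2$ and
$\|K_e\|\le\beta$. Since $P_ef=f-f_e$, we have
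$$
\langle K_ef,f\rangle-\langle P_eK_eP_ef,f\rangle
=2\,\mathrm{Re}\langle K_ef,f_e\rangle-\langle K_ef_e,f_e\rangle .
$$
By \eqref{eq_response} and Cauchy--Schwarz, the sum over $e$ of the right-hand
side has absolute value at most $2\beta\sqrt{C_1}+\beta C_1\le3C_1\beta$. The
twist of $b_0$ has norm at most $1$, so \eqref{eq_split} gives
$\sum_e\langle K_ef,f\rangle\ge\lambda^R-1$. In view of \eqref{eq_certified},
$$
\sum_e\langle P_eK_eP_ef,f\rangle\ge\lambda^R-1-3C_1\beta\ge1 .
$$

Now sum this over $N=N_\pi(s,\sigma)$ orthonormal eigenvectors, and let $\Pi$ be
the projection onto their span. We obtain
$$
N\le\sum_e\Trace(\Pi P_eK_eP_e)\le\sqrt N\sum_e\|P_eK_eP_e\|_{\HS},
$$
and the lemma follows from one more application of Cauchy--Schwarz.
\end{proof}

\subsection{Averaging Over One Edge}

\begin{lemma}\label{le_schur}
Let $M$ be the number of NB walks in $B$ of length at most $L$. Fix $\sigma$ off
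an edge $e$, and let its value on $e$ be uniform in $G$. For any fixed
orthogonal projection $P$,
$$
\EE\,\|PK_eP\|_{\HS}^2\le M^2\,\frac{(\rank P)^2}{\dim\pi}.
$$
\end{lemma}

\begin{proof}
Let $x$ be the value of $\sigma$ on one orientation of $e$, and let
$U=1\otimes1\otimes\pi(x)$. Because of the girth, an NB walk of length at most
$L$ traverses $e$ at most once. So $K_e$ is a sum of at most $M$ terms
$SU^{\pm1}T$, where $S$ and $T$ have norm at most $1$ and do not depend on $x$.

Let $Z$ be positive semidefinite. By Schur's lemma, $\EE[U^{\pm1}ZU^{\mp1}]$ is
the partial trace of $Z$ over $V_\pi$, tensored with the identity and divided by
$\dim\pi$. Its norm is thus at most $\Trace(Z)/\dim\pi$. Taking $Z=TPT^*$, we get
$$
\EE\,\|PSU^{\pm1}TP\|_{\HS}^2\le
\frac{\Trace(S^*PS)\,\Trace(TPT^*)}{\dim\pi}\le\frac{(\rank P)^2}{\dim\pi}.
$$
The triangle inequality in $L^2$ completes the proof.
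\end{proof}

\section{Proof of the Main Theorem on Kernels}\label{se_proof}

Fix $d$. For $\tau>0$, consider the following statement.

\smallskip\noindent
$\mathbf S(\tau)$: For every $r\ge1$ there is a $g$ such that, whenever $B$ has
degrees at most $d$ and girth at least $g$, and $a$ is a self-adjoint kernel on
$B$ of radius $r$ with $\|a\|\le1$, we have
$$
\Prob_{\sigma\in\cC_p(B)}\Bigl[\,\max_{\pi\in\Irr(G_p)}\|a_{\pi,\sigma}\|>e^{\tau r}
\Bigr]=O(p^{-1/2}).
$$

\smallskip
Here and in the rest of this section, implied constants may depend on everything
except $p$ and $\pi$. By \eqref{eq_trivial}, $\mathbf S(\tau)$ holds for
$\tau\ge2\log d$. We will show that
\begin{equation}\label{eq_step}
\mathbf S(3\tau/2)\ \Longrightarrow\ \mathbf S(\tau).
\end{equation}
It follows that $\mathbf S(\tau)$ holds for all $\tau>0$. Theorem~\ref{th_kernels}
is the case $\tau=\log(1+\epsilon)/r$, applied to $a/\|a\|$.

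\subsection{The Choice of Constants}

Assume $\mathbf S(3\tau/2)$, and fix $r$. Put
$$
c=\frac{\tau}{5\log d},\qquad J=\lceil4/c\rceil,\qquad
\eta=\frac{e^{\tau r}-e^{0.9\tau r}}{J},\qquad s_j=e^{0.9\tau r}+j\eta .
$$
Thus $s_J=e^{\tau r}$. With $C_1$ as in Lemma~\ref{le_cavity}, choose an even $R$
so large that $L=rR$ satisfies
\begin{equation}\label{eq_choiceR}
e^{0.9\tau L}\ge2+12\,C_1L^2e^{0.75\tau L}.
\end{equation}
Let $g$ be the larger of $L+2$ and the girth that $\mathbf S(3\tau/2)$ requires
for radius $L$. All these choices depend only on $d$, $r$, and $\tau$.

Now let $B$ and $a$ be as in $\mathbf S(\tau)$, and let $b=a^R$ and $m=\#E_B$.

\begin{definition}\label{de_certified}
A connection $\sigma$ is \emph{certified} if it is tangle-free and
$$
\bigl\|b^\sharp_{\pi,\sigma}\bigr\|\le16L^4e^{3\tau L/2}
\quad\text{for all }\pi\in\Irr(G_p).
$$
\end{definition}

By Lemma~\ref{le_cert}, $\mathbf S(3\tau/2)$ applies to the kernel
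$b^\sharp/(16L^4)$. Together with Lemma~\ref{le_tangles}, this gives
\begin{equation}\label{eq_q0}
\Prob[\sigma\text{ is not certified}]=O(p^{-1/2}).
\end{equation}
By \eqref{eq_choiceR}, a certified connection satisfies \eqref{eq_certified} for
every $s\ge s_0$ and every $\pi\in\Irr(G_p)$.

\subsection{The Expected Number of Outliers of Certified Covers}

The probability \eqref{eq_q0} is much too large to be ignored in an expected count of
eigenvalues. We therefore keep indicator functions inside all expectations,
and arrange that they do not involve the variable being averaged.

Let $\sigma,\omega_1,\ldots,\omega_J$ be independent samples of $\cC_p(B)$. Let
$\sigma^{e,j}$ agree with $\omega_j$ on the edge $e$ and with $\sigma$ elsewhere.
Let $I_0(\sigma)$ be the indicator that $\sigma$ is certified, and define
recursively
$$
I_j(\sigma;\omega_1,\ldots,\omega_j)=I_0(\sigma)\prod_{e\in E_B}
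I_{j-1}(\sigma^{e,j};\omega_1,\ldots,\omega_{j-1}).
$$
The tuples $(\sigma^{e,j},\omega_1,\ldots,\omega_{j-1})$ and
$(\sigma,\omega_1,\ldots,\omega_{j-1})$ have the same distribution. Hence
$\Prob[I_j=0]\le\Prob[I_0=0]+m\Prob[I_{j-1}=0]$, and so
\begin{equation}\label{eq_qJ}
\Prob[I_J=0]=O(p^{-1/2}).
\end{equation}

For $\pi\in\Irr(G_p)$, put
$$
x_j(\pi)=\EE\bigl[I_j(\sigma;\omega_1,\ldots,\omega_j)\,N_\pi(s_j,\sigma)\bigr].
$$

\begin{lemma}\label{le_recursion}
For $p$ sufficiently large, $1\le j\le J$, and $\pi\in\Irr(G_p)$, we have
$$
x_j(\pi)\le m^2M^2p^{-c}\,x_{j-1}(\pi),
$$
with $M$ as in Lemma~\ref{le_schur}.
\end{lemma}

\begin{proof}
Write $I^e=I_{j-1}(\sigma^{e,j};\omega_1,\ldots,\omega_{j-1})$. We apply
Lemma~\ref{le_cavity} with $s=s_j$ and $\sigma^e=\sigma^{e,j}$, so that
$\rank P_e=N_\pi(s_{j-1},\sigma^{e,j})$. If $I_j=1$, then $\sigma$ is certified
and every $I^e$ equals $1$. Therefore
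$$
I_j\,N_\pi(s_j,\sigma)\le m\sum_eI^e\,\|P_eK_eP_e\|_{\HS}^2 .
$$
Neither $I^e$ nor $P_e$ depends on the value of $\sigma$ on $e$. Averaging over
that value first, and using Lemma~\ref{le_schur}, we get
$$
x_j(\pi)\le mM^2\sum_e
\EE\Bigl[I^e\,\frac{N_\pi(s_{j-1},\sigma^{e,j})^2}{\dim\pi}\Bigr].
$$
If $I^e=1$, then $\sigma^{e,j}$ is tangle-free, and Lemma~\ref{le_sparse} gives
$N_\pi(s_{j-1},\sigma^{e,j})\le p^{-c}\dim\pi$. So each of the $m$ expectations is
at most $p^{-c}x_{j-1}(\pi)$.
\end{proof}

\subsection{Conclusion}

Clearly $x_0(\pi)=O(\dim\pi)$, and $\sum_\pi\dim\pi\le\#G_p\le p^3$. Applying
Lemma~\ref{le_recursion} $J$ times gives
$$
\sum_{\pi\in\Irr(G_p)}x_J(\pi)=O(p^{3-cJ})=O(p^{-1}).
$$
If $\|a_{\pi,\sigma}\|>e^{\tau r}$ for some $\pi\in\Irr(G_p)$, then either
$I_J=0$ or $I_JN_\pi(s_J,\sigma)\ge1$. By \eqref{eq_qJ} and Markov's inequality,
this has probability $O(p^{-1/2})$. This proves \eqref{eq_step}, and with it
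Theorem~\ref{th_kernels}.\qed

\section{Towers, and Proofs of the Results on Graphs}\label{se_towers}

Theorem~\ref{th_first} is Theorem~\ref{th_kernels} for the adjacency kernel, whose
norm is at most $d$, with $\epsilon/d$ in place of $\epsilon$. To build towers we
absorb the covers already chosen into the coefficients of the kernel.

\begin{proposition}\label{pr_tower}
Let $B$, $a$, and $\epsilon$ be as in Theorem~\ref{th_kernels}. There are primes
$p_1<p_2<\cdots$ and $G_{p_i}$-connections $\sigma_i$ with the following
properties. Let $H_n=G_{p_1}\times\cdots\times G_{p_n}$, and let $\sigma^{(n)}$
be the $H_n$-connection $(\sigma_1,\ldots,\sigma_n)$. Then
$$
\|a_{\pi,\sigma^{(n)}}\|\le(1+\epsilon)\|a\|
\quad\text{for all $n$ and all }\pi\in\Irr(H_n),
$$
and the girth of $B_{\sigma^{(n)}}$ tends to infinity.
\end{proposition}

\begin{proof}
Suppose that $\sigma^{(n-1)}$ has been chosen, where $H_0$ is trivial. Let $\rho$
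be the regular representation of $H_{n-1}$, and define
$$
a'(w)=a(w)\otimes\rho\bigl(\sigma^{(n-1)}(w)\bigr).
$$
This is a self-adjoint kernel of radius $r$. Fix $o\in V_{\widehat B}$. The block
diagonal unitary whose block at $x$ is $1\otimes\rho(\sigma^{(n-1)}([o,x]))$
conjugates $\widehat a\otimes1$ to the lift of $a'$. Hence $\|a'\|=\|a\|$.

By Theorem~\ref{th_kernels} and Lemma~\ref{le_tangles}, for any large enough
prime $p_n$ there is a tangle-free $\sigma_n$ such that
$\|a'_{\pi,\sigma_n}\|\le(1+\epsilon)\|a\|$ for all $\pi\in\Irr(G_{p_n})$. Since
$a'_{\pi,\sigma_n}=a_{\rho\otimes\pi,\sigma^{(n)}}$, this covers every
irreducible representation of $H_n$ that is nontrivial on the last factor. The
other members of $\Irr(H_n)$ are covered by induction. Finally,
$B_{\sigma^{(n)}}$ covers $B_{\sigma_n}$, so its girth exceeds $n_{p_n}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{co_graphs}]
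We may assume that $2\sqrt{d-1}+\epsilon<d$. Let $g=g(d,1,\epsilon/d)$. Consider
a uniformly random $d$-regular graph on a large even number of vertices. With
probability tending to one, all its eigenvalues but the largest have absolute
value at most $2\sqrt{d-1}+\epsilon$ \cite{Fri}. With probability tending to a
positive limit, its girth is at least $g$ \cite{Bol}. Let $B$ have both
properties, and apply Proposition~\ref{pr_tower} to its adjacency kernel, with
$\epsilon/d$ in place of $\epsilon$. The graphs $B_n=B_{\sigma^{(n)}}$ satisfy the
eigenvalue bound, and in particular they are connected.
\end{proof}

\section{Proofs of the Results on Surfaces}\label{se_surfaces}

Write $X=\Gamma\backslash\HH$, where $\HH$ is the hyperbolic plane. For a
representation $\rho$ of $\Gamma$, let $\Delta_\rho$ be the Laplacian on the space
$L^2(X,\rho)$ of square integrable sections of the associated flat bundle. For
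$z=\sum_\gamma z_\gamma\otimes\gamma\in M_k(\CC)\otimes\CC[\Gamma]$, let
$z(\rho)=\sum_\gamma z_\gamma\otimes\rho(\gamma)$. We write $\mathrm{reg}_\Gamma$
for the regular representation. Thus $L^2(X,\mathrm{reg}_\Gamma)=L^2(\HH)$, where
the bottom of the spectrum is $1/4$.

\subsection{From Group Algebras to Laplacians}

The principle in the next lemma is due to Hide and Magee \cite{HM}. We include a
proof, which uses the heat operator as in \cite{HMN}.

\begin{lemma}\label{le_transfer}
For each $\epsilon>0$ there are a self-adjoint
$z\in M_k(\CC)\otimes\CC[\Gamma]$, for some $k$, and a $\delta>0$ with the
following property. If $\rho$ is a finite dimensional representation with
$\|z(\rho)\|\le\|z(\mathrm{reg}_\Gamma)\|+\delta$, then $\Delta_\rho$ has no
spectrum below $1/4-\epsilon$.
\end{lemma}

\begin{proof}
Choose smooth real functions $\chi_1,\chi_2$ on $X$ with $\chi_1^2+\chi_2^2=1$ and
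$|\nabla\chi_1|^2+|\nabla\chi_2|^2\le\epsilon/2$, such that $\chi_1$ has compact
support $D$ and $\chi_2$ is supported in the cusps. In a cusp with coordinates
$x+iy$, slowly varying functions of $\log y$ will do. If $X$ is closed, take
$\chi_1=1$. Put
$$
T_\rho=1_D\,e^{-\Delta_\rho}\,1_D,\qquad
\delta=\bigl(e^{-1/4+\epsilon/2}-e^{-1/4}\bigr)/4 .
$$

Suppose that $\Delta_\rho$ has spectrum below $1/4-\epsilon$. Then some smooth
compactly supported section $u$ has $\|\nabla u\|^2<(1/4-\epsilon)\|u\|^2$. The
product rule gives
$$
\|\nabla(\chi_1u)\|^2+\|\nabla(\chi_2u)\|^2\le\|\nabla u\|^2+(\epsilon/2)\|u\|^2 .
$$
Hardy's inequality in the variable $y$ gives
$\|\nabla(\chi_2u)\|^2\ge\|\chi_2u\|^2/4$. Hence
$\|\nabla(\chi_1u)\|^2<(1/4-\epsilon/2)\|\chi_1u\|^2$. Jensen's inequality for the
spectral measure of $\chi_1u$ now shows that
\begin{equation}\label{eq_heat}
\|T_\rho\|\ge e^{-1/4+\epsilon/2}=e^{-1/4}+4\delta .
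\end{equation}

We next approximate $T_\rho$ uniformly in $\rho$. Identify $D$ with a bounded
measurable subset of a fundamental domain in $\HH$. Then
$T_\rho=\sum_\gamma T_\gamma\otimes\rho(\gamma)$, where $T_\gamma$ is the operator
on $L^2(D)$ with integral kernel $q(x,\gamma y)$, and $q$ is the heat kernel of
$\HH$ at time one. Replace $q$ by zero beyond a large distance. By the Schur test,
this changes $T_\rho$ by at most the mass of the discarded tail, which we can make
less than $\delta/2$ for every $\rho$ at once. Finitely many terms remain, each
with a Hilbert--Schmidt coefficient. Compressing these coefficients to a large
finite dimensional subspace of $L^2(D)$ gives a self-adjoint $z$ with
$\|T_\rho-z(\rho)\|\le\delta$ for all $\rho$, including $\mathrm{reg}_\Gamma$.

It follows that $\|z(\mathrm{reg}_\Gamma)\|\le e^{-1/4}+\delta$. So the hypothesis
on $\rho$ implies $\|T_\rho\|\le e^{-1/4}+3\delta$, which contradicts
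\eqref{eq_heat}.
\end{proof}

\subsection{Two Results That We Quote}

\begin{theorem}[Louder--Magee \cite{LM}]\label{th_LM}
Let $\Gamma$ be the fundamental group of a closed orientable surface of genus at
least two. There are homomorphisms $\phi_i$ from $\Gamma$ to free groups $F_i$
such that, for all $z\in\CC[\Gamma]$,
$$
\limsup_{i\to\infty}\|z(\mathrm{reg}_{F_i}\circ\phi_i)\|\le
\|z(\mathrm{reg}_\Gamma)\| .
$$
\end{theorem}

\begin{theorem}[Bordenave--Collins \cite{BC}]\label{th_BC}
Let $F$ be a free group of finite rank at least two, acting on a set $Y$ through
independent uniform permutations, one for each generator. Let $\ell^2_0(Y)$ be the
representation on functions of sum zero. For all $z\in\CC[F]$, we have
$\|z(\ell^2_0(Y))\|\to\|z(\mathrm{reg}_F)\|$ in probability as $\#Y\to\infty$.
\end{theorem}

In both theorems the upper bound extends to $z$ with matrix coefficients. Indeed,
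it says that a sequence of representations induces a $*$-homomorphism from the
reduced $C^*$-algebra to the quotient of their product by the null sequences, and
$*$-homomorphisms are completely contractive. [In Theorem~\ref{th_BC}, pass first
to almost surely convergent subsequences.]

We also use two facts about the Schreier graph of $Y$ in Theorem~\ref{th_BC}. It is
connected with probability tending to one. For each fixed $g$, it has girth at
least $g$ with probability tending to a positive limit, since its numbers of short
cycles are asymptotically independent and Poisson \cite{DJPP}.

\subsection{Proof of Theorem~\ref{th_second}}

Take $z$ and $\delta$ from Lemma~\ref{le_transfer}. We first choose a
homomorphism $\phi\colon\Gamma\to F$, with $F$ free of finite rank at least two,
such that $z'=\phi(z)$ satisfies
$$
\|z'(\mathrm{reg}_F)\|\le\|z(\mathrm{reg}_\Gamma)\|+\delta/2 .
$$
If $X$ has cusps, then $\Gamma$ is free and we take the identity. If $X$ is
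closed, we use Theorem~\ref{th_LM}. Passing to a free subgroup that contains the
image, or adding free generators, does not change the norm.

Let $d$ be twice the rank of $F$, and let $r\ge1$ bound the word length on the
support of $z'$. Choose $\epsilon'>0$ with
$\epsilon'\|z'(\mathrm{reg}_F)\|\le\delta/2$. By Theorem~\ref{th_BC} and the facts
after it, there is a finite $F$-set $Y$ whose Schreier graph $B$ is connected and
has girth at least $g(d,r,\epsilon')$, and for which
\begin{equation}\label{eq_base}
\|z'(\ell^2_0(Y))\|\le\|z'(\mathrm{reg}_F)\|+\delta/2 .
\end{equation}

An NB walk in $B$ reads a reduced word $u_1,\ldots,u_\ell$ in the generators and
their inverses. Let $a$ assign to it the coefficient of $u_\ell\cdots u_1$ in
$z'$. Then $a$ is a self-adjoint kernel of radius $r$ whose lift is
$z'(\mathrm{reg}_F)$. Let $H_n$ and $\sigma^{(n)}$ be given by
Proposition~\ref{pr_tower}, with $\epsilon'$ in place of $\epsilon$. The cover
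$B_{\sigma^{(n)}}$ is the Schreier graph of an action of $F$ on $Y\times H_n$, and
this action commutes with right multiplication by $H_n$. Letting $\Gamma$ act through
$\phi$, we define
$$
X'=\Gamma\backslash(\HH\times Y),\qquad
X_n=\Gamma\backslash(\HH\times Y\times H_n).
$$

The representation $\ell^2(Y\times H_n)$ of $\Gamma$ is a direct sum of
\begin{enumerate}
\item one copy of the trivial representation;
\item the representation $\ell^2_0(Y)$; and
\item representations on $\ell^2(Y)\otimes V_\pi$ with $\pi\in\Irr(H_n)$, in which
$z$ acts as $a_{\pi,\sigma^{(n)}}$.
\end{enumerate}
By \eqref{eq_base} and Proposition~\ref{pr_tower}, every summand $\rho$ of the
second or third kind has $\|z(\rho)\|\le\|z(\mathrm{reg}_\Gamma)\|+\delta$. By
Lemma~\ref{le_transfer}, these summands contribute no spectrum below
$1/4-\epsilon$. The first summand contributes the spectrum of $X$. This proves
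claim~(2).

In particular $0$ is a simple eigenvalue of $X_n$, so $X_n$ and $X'$ are
connected. The group $H_n$ acts freely on $X_n$ with quotient $X'$, and the
projections $H_n\to H_{n-1}$ make the $X_n$ into a tower. This proves claim~(1).
If $X$ has cusps, then $\Gamma=F$, and a nontrivial element of $\pi_1(X_n)$ has
word length at least the girth of $B_{\sigma^{(n)}}$. This tends to infinity,
which proves claim~(3).\qed

\begin{proof}[Proof of Corollary~\ref{co_selberg}]
We may assume that $\epsilon<1/4$. For the first part, apply
Theorem~\ref{th_second} to $\Gamma(2)\backslash\HH$, which has no nonzero spectrum
below $1/4$ \cite{Hux}. For the second part, apply it to the Bolza surface, which
is closed and arithmetic and has $\lambda_1>3$ \cite{Jen}.
\end{proof}

Our towers of closed surfaces factor through a free group, so we do not obtain
claim~(3) for them. It would be interesting to do so. It would be still more
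interesting to remove the girth hypothesis from Theorem~\ref{th_first}. That
hypothesis enters only through Lemmas~\ref{le_cert} and~\ref{le_schur}, where it
keeps a walk from meeting the resampled edge twice.

\appendix

\section{Definition Summary and Notes}

\noindent
Definitions~\ref{de_connection}--\ref{de_nonalon}: \emph{connections} $\sigma$,
their covers $B_\sigma$, the model $\cC_p(B)$, and \emph{new} eigenvalues.
Connections are also known as voltage assignments.

\smallskip\noindent
Definitions~\ref{de_kernel} and~\ref{de_twisted}: \emph{kernels}, their
\emph{size}, \emph{radius}, \emph{lift}, and \emph{twist}, and the count
$N_\pi(s,\sigma)$. The norm $\|a\|$ is always taken on the universal cover.

\smallskip\noindent
Definition~\ref{de_tangle}: \emph{tangles} and \emph{tangle-free} connections.
These concern cycles in the cover of length up to a multiple of $\log p$, whereas
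the girth required of the base is a constant.

\smallskip\noindent
Definitions~\ref{de_middle} and~\ref{de_certified}: \emph{middle positions}, the
\emph{certificate} $b^\sharp$, and \emph{certified} connections. The words are
borrowed from the certified traces of \cite{FK}, where a certificate is a vector of
edge lengths. In both settings it gives a bound on growth that lets the trace
estimates be used.

\end{document}
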